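\documentclass[12pt]{amsart}

\usepackage{amssymb}

\newtheorem{pr}{Proposition}
\newtheorem{lm}{Lemma}
\newtheorem{tm}{Theorem}
\newtheorem{cor}{Corollary}

\newcommand{\proj}{\mathbf P}
\newcommand{\oh}{\mathcal O}
\newcommand{\com}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathcal T}
\newcommand{\VV}{\mathcal V}
\newcommand{\WW}{\mathcal W}
\newcommand{\LL}{\mathcal L}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\End}{\mathcal{E}nd}

\begin{document}
\title{Hermitian nets and 6-Selmer spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\pagestyle{plain}
\setcounter{section}{-1}
\section{\bf Introduction}

Let $E$ be an elliptic curve of height $h$ over $K=\com(t)$, with
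minimal Weierstrass equation
$$y^2=x^3+ax+b,\qquad a\in H^0(\proj^1,\oh(4h)),\quad
b\in H^0(\proj^1,\oh(6h)).$$
As the Brauer group of $K$ vanishes, a class in $H^1(K,E[n])$ is a
pair $(\Gamma,H)$, where $\Gamma$ is a torsor under $E$ and $H$ is a
line bundle of degree $n$ on $\Gamma$ (see [CFOSS]). The class lies in
the Selmer group $\Sel_n(E)$ if $\Gamma$ has a point over every
completion of $K$. A Selmer class is thus a genus one fibration over
$\proj^1$, without multiple fibers, with a polarization of degree $n$
on the generic fiber.

Let $\WW_h$ be the space of pairs $(a,b)$ for which $4a^3+27b^2$ has
$12h$ distinct zeros. The groups $\Sel_n(E)$ are the fibers of a finite
\'etale cover
\begin{equation}
\label{cover}
\Sel_{n,h}\to \WW_h
\end{equation}
of degree $n^{12h-4}$, defined over $\Q$. The total space is the
{\em Selmer space}. For $h\geq 2$, it has $\sum_{m|n}m$ irreducible
components ([dJF], [L]).

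For $n=2,3,4,5$, a pair $(\Gamma,H)$ is given by a binary quartic, a
ternary cubic, two quadrics, or the Pfaffians of a $5\times 5$
alternating matrix of linear forms. The coefficients of these equations
are free parameters. The same models are the starting point of the work
of Bhargava and Shankar on average ranks (see [BS], [BH]). They have
been applied over function fields in [dJ], [dJF], and [HLN]. For $n=6$,
the curve $\Gamma\subset\proj^5$ is cut out by nine quadrics which can
not be chosen freely. Alternatively, a class is a binary quartic
together with a ternary cubic having the same invariants [F]. In height
$h$, the latter condition amounts to $10h+2$ nonlinear equations.

The question is whether the general Selmer class can be written in
terms of free parameters for some $n>5$. We answer it for $n=6$
(Theorem \ref{main}):
\begin{quote}
{\em For every $h\geq 2$, each of the $12$ irreducible components of
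$\Sel_{6,h}$ is defined over $\Q$ and is unirational over $\Q$.}
\end{quote}

The parametrization is explicit. Fix $\epsilon\in\{0,1\}$ and
$j\in\{0,1,2\}$, and consider the following data:
\begin{enumerate}
\item[(i)] A double cover $B\to\proj^1$ of genus $g=h-1-\epsilon$.
\item[(ii)] A bundle $W$ on $B$ of rank 3 and degree $g+1-j-\epsilon$.
\item[(iii)] A map $\oh^{3-j}\oplus\oh(1)^j\to\VV(W)$, where $\VV(W)$
is the rank 9 bundle on $\proj^1$ of Hermitian forms on $W$.
\end{enumerate}
The Weil restriction of $\proj(W)$ from $B$ to $\proj^1$ has general
fiber $\proj^2\times\proj^2$. The three forms (iii) cut out a surface
in it which is fibered in genus one curves of degree 6. We prove that
the six choices of $(\epsilon,j)$ dominate the six components of
$\Sel_{6,h}$ consisting of classes of exact order 6.

In Section \ref{herm}, the bundle $\VV(W)$ is shown to be balanced for
general $W$ if $g\geq1$. The maps (iii) then form a vector bundle over
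an open set of the data (i-ii). In Section \ref{nets}, we prove that
every fiber of the general surface is integral. Bertini's Theorem does
not suffice here, since the forms (iii) need not move freely when $W$
is fixed. The deformations of $W$ supply the missing directions. In
Section \ref{selmer}, the curve $B$ is recovered inside the relative
Picard scheme of the surface. Dominance follows from a dimension count.

The correspondence between nets of bilinear forms on
$\proj^2\times\proj^2$ and genus one curves with two line bundles of
degree 3 is classical. It is developed over general fields, together
with Hermitian variants, by Bhargava and Ho (in part with O'Neil) in
[BH]. Twisted forms of $\proj^2\times\proj^2$ attached to a double cover
also occur in the study of sextic del Pezzo fibrations [AHTV]. The
closest earlier results on the cover (\ref{cover}) are those of de Jong
and Friedman [dJF], who determine its monodromy and the generic
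splitting type of the direct image of $H$, and of Landesman [L]. We use
their count of components. We know of no earlier unirationality result
in all heights for any $n>5$. We do not decide whether the components
are rational, and we do not treat $n\geq 7$.

\section{\bf Hermitian forms}
\label{herm}
\subsection{Definitions}
We work over $\com$ until the last step of Section \ref{selmer}. The
slope of a bundle is denoted by $\mu$. A bundle on $\proj^1$ is
{\em balanced} if the degrees of its summands differ by at most 1.

Let $\varphi:B\to\proj^1$ be a nonsingular connected double cover of
genus $g$. Pull-back by the covering involution is denoted by a bar.
Let $W$ be a vector bundle on $B$. Define
$$\TT(W)\subset\varphi_*(W\otimes\overline W)$$
to be the subsheaf fixed by the involution
$w_1\otimes\overline w_2\mapsto w_2\otimes\overline w_1$. Since $\TT(W)$
is a direct summand, it is locally free and commutes with base change.
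The bundle $W$ is trivial over the preimages of small open sets of
$\proj^1$. In such a frame, the sections of $\TT(W)$ are the matrices
$M$ over $\oh_B$ satisfying $\overline M{}^t=M$.

The {\em bundle of Hermitian forms} is the dual
$$\VV(W)=\TT(W)^\vee.$$
A rational section of $\VV(W)$ is a matrix $A=\overline A{}^t$ of
rational functions on $B$, acting by $M\mapsto\tr(AM)$. The matrix of a
regular section may have simple poles at the ramification points.

For a line bundle $L$, we have $\TT(L)=\Nm(L)\cong\oh(\deg L)$ and
\begin{equation}
\label{twist}
\TT(W\otimes L)=\TT(W)\otimes\Nm(L).
\end{equation}
An exact sequence of bundles $0\to W'\to W\to W''\to0$ induces a
filtration of $\TT(W)$ with successive quotients
\begin{equation}
\label{filt}
\TT(W'),\qquad \varphi_*(W'\otimes\overline{W''}),\qquad \TT(W'').
\end{equation}
The filtration splits if the sequence does. Recall
$\deg\varphi_*L=\deg L-(g+1)$. For $W$ of rank 3, a full flag therefore
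gives
\begin{equation}
\label{degree}
\deg\TT(W)=3\deg W-3(g+1).
\end{equation}

\subsection{General bundles}
From now on, $W$ has rank 3. The stack of such bundles of fixed degree
is nonsingular and irreducible. A {\em general} bundle is one in a dense
open substack. The following inequality is well known (see [La]).

\begin{lm}
\label{segre}
Let $g\geq1$, and let $W$ be general. Every subbundle $0\neq W'\neq W$
satisfies
$$\mu(W/W')-\mu(W')\geq g-1.$$
In particular, $W$ is semistable.
\end{lm}
\begin{proof}
Let $D$ be an irreducible variety with a smooth morphism to the stack
of bundles. The subbundles violating the inequality are parametrized by
a scheme of finite type over $D$. Suppose this scheme dominates $D$. By
generic smoothness, one of these subbundles $W'\subset W$ extends along
every first order deformation of $W$. The obstruction map
$$H^1(\End(W))\to H^1(W'^\vee\otimes W/W')$$
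is then zero. It is also surjective. Hence
$\chi(W'^\vee\otimes W/W')\geq0$. By Riemann-Roch, $W'$ satisfies the
inequality, a contradiction.
\end{proof}

\begin{pr}
\label{balanced}
If $g\geq1$ and $W$ is general, then $\VV(W)$ is balanced.
\end{pr}
\begin{proof}
The argument is of Petri type. Suppose the generic splitting type is
not balanced. After twisting by (\ref{twist}), we may assume that
$H^0(\TT(W))$ and $H^1(\TT(W))$ are both nonzero for general $W$. By
Serre duality, there is a nonzero map
$$A:\TT(W)\to\omega_{\proj^1}.$$

Let $M\in H^0(\TT(W))$. Since $h^0$ is constant near $W$, the section
$M$ extends along every first order deformation of $W$. Therefore, the
map
$$\varphi_*\End(W)\to\TT(W),\qquad x\mapsto xM+M\overline x{}^t$$
is zero on $H^1$. Its composition with $A$ is
$$x\mapsto \tr(MAx)+\overline{\tr(MAx)}.$$
By Serre duality again, a map to $\omega_{\proj^1}$ which is zero on
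$H^1$ is zero. The trace pairing is nondegenerate at the generic point,
so $MA=0$. Taking conjugate transposes, we obtain
\begin{equation}
\label{petri}
AM=0\quad\text{for all } M\in H^0(\TT(W)).
\end{equation}

Choose $M\neq0$, and let $W'\subset W$ be the saturation of its image.
The determinant of $M$ on $W'$ is a nonzero section of
$\det W'\otimes\det\overline{W'}$. Hence $\deg W'\geq0$, and
$\deg W\geq0$ by semistability.

If the matrix $A$ had rank 1, the map $A$ would factor through
$\TT(W'')$ for a quotient line bundle $W''$ of $W$. Then
$\deg W''\leq-2$, contrary to semistability. By (\ref{petri}), $A$ must
have rank 2, its kernel is the line bundle $W'$, and every section of
$\TT(W)$ lies in $\TT(W')$. Thus
$$h^0(\TT(W))=\deg W'+1.$$
On the other hand, $\deg W\geq3\deg W'+2g-2$ by Lemma \ref{segre}.
Formula (\ref{degree}) yields
$$\chi(\TT(W))=3\deg W-3g+6\geq 9\deg W'+3g.$$
We find $\chi>h^0$, which is impossible.
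\end{proof}

\subsection{Numerical data}
Fix $h\geq2$, $\epsilon\in\{0,1\}$, and $j\in\{0,1,2\}$. Let
\begin{equation}
\label{data}
g=h-1-\epsilon,\qquad \deg W=g+1-j-\epsilon,\qquad
U=\oh^{3-j}\oplus\oh(1)^j.
\end{equation}
We write $\VV=\VV(W)$. By (\ref{degree}), $\deg\VV=3(j+\epsilon)$. Call
$W$ {\em admissible} if $\VV$ is globally generated and has at least
$3j$ summands of positive degree. Admissibility is an open condition.
For admissible $W$,
\begin{equation}
\label{sections}
H^1(U^\vee\otimes\VV)=0,\qquad \dim\Hom(U,\VV)=27+9\epsilon.
\end{equation}

\begin{cor}
For every $B$, the general $W$ is admissible.
\end{cor}
\begin{proof}
For $g\geq1$, apply Proposition \ref{balanced}. If $g=0$, then
$\epsilon=1$ and the general bundle is
$W=\oh_B^{3-j}\oplus\oh_B(-1)^j$. By (\ref{filt}), the bundle $\VV$ is
$$\oh^6\oplus\oh(1)^3,\qquad \oh^3\oplus\oh(1)^6,\qquad
\oh\oplus\oh(1)^7\oplus\oh(2)$$
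for $j=0,1,2$ respectively.
\end{proof}

\section{\bf Nets}
\label{nets}
\subsection{The Weil restriction}
Let $X\to\proj^1$ be the Weil restriction along $\varphi$ of the bundle
$\proj(W)$ of lines in $W$. For a scheme $R$ over $\proj^1$, a point of
$X(R)$ is a line subbundle of $W$ on $R\times_{\proj^1}B$. The morphism
$X\to\proj^1$ is quasi-projective and smooth of relative dimension 4
(see [BLR], \S 7.6).

Let $q:X\times_{\proj^1}B\to X$ be the projection, and let
$\LL^{-1}\subset W$ be the universal subbundle. Define $H=\Nm(\LL)$. A
local generator $w$ of $\LL^{-1}$ determines the Hermitian matrix
$w\overline w{}^t$. We obtain a map $H^{-1}\to\TT(W)$ on $X$ and,
dually, a map
\begin{equation}
\label{eval}
\VV\to H.
\end{equation}
The relative tangent bundle of $X$ is $q_*(\LL\otimes W/\LL^{-1})$. Its
determinant is $\Nm(\LL^3\otimes\det W)\otimes(\det q_*\oh)^2$. Hence
\begin{equation}
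\label{canX}
\omega_{X/\proj^1}\cong H^{-3}\otimes\oh_{\proj^1}(2g+2-\deg W).
\end{equation}

Let $p\in\proj^1$. If $p$ is not a branch point, then
$X_p=\proj^2\times\proj^2$, the bundle $H$ is $\oh(1,1)$, and $\VV_p$ is
the space of bilinear forms.

If $p$ is a branch point, let $s$ be a local coordinate on $B$ with
$\overline s=-s$. A point of $X_p$ is a vector $w=u+sv$ over
$\com[s]/(s^2)$ with $u\neq0$, up to units. Thus $X_p$ is the total
space of the tangent bundle of $\proj^2$. Since
$$w\overline w{}^t=uu^t+s(vu^t-uv^t),$$
the elements of $\VV_p$ are the expressions
$$Q(u)+c\cdot(u\times v),$$
where $Q$ is a quadratic form and $c\in\com^3$. Here, $H$ is the
pull-back of $\oh_{\proj^2}(2)$.

\subsection{Nets at a point}
A {\em net at $p$} is a linear map $A:U_p\to\VV_p$. We view $A$ as a
triple of forms $(A_1,A_2,A_3)$. Let $\Gamma\subset X_p$ be the zero
scheme of the triple. The net is {\em good} in the following two cases:
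\begin{enumerate}
\item[(a)] The point $p$ is not a branch point, and $\Gamma$ is an
integral curve which is nonsingular or has a single node.
\item[(b)] The point $p$ is a branch point, and
$A_i=Q_i(u)+(u\times v)_i$ in some basis of $U_p$, where
$\sum u_iQ_i(u)=0$ is a nonsingular plane cubic.
\end{enumerate}
The map $v\mapsto u\times v$ identifies $\com^3/\com u$ with $u^\perp$.
Hence, in case (b), $\Gamma$ projects isomorphically onto the cubic. In
both cases, the good nets form an open set invariant under the group
$$G_p=\operatorname{GL}(U_p)\times
\operatorname{Aut}(W|_{\varphi^{-1}(p)}),$$
where $\varphi^{-1}(p)$ is the scheme-theoretic fiber.

\begin{lm}
\label{good}
For a good net, $\Gamma$ is a projective curve of arithmetic genus $1$
with the following properties:
\begin{enumerate}
\item[(i)] $H$ has degree $6$ on $\Gamma$, and
$0\to U_p\to\VV_p\to H^0(\Gamma,H)\to0$ is exact.
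\item[(ii)] For each $x\in B$ over $p$, the bundle $\LL_x$ has degree
$3$ on $\Gamma$, and $W_x^\vee\to H^0(\Gamma,\LL_x)$ is an isomorphism.
\item[(iii)] The map $\varphi^{-1}(p)\to\Pic^3(\Gamma)$ defined by $\LL$
is a closed embedding.
\end{enumerate}
\end{lm}
\begin{proof}
In case (a), the genus and properties (i-ii) follow from the Koszul
resolution
$$0\to\oh(-3,-3)\to\oh(-2,-2)^3\to\oh(-1,-1)^3\to\oh\to\oh_\Gamma\to0$$
and its twists by $\oh(1,1)$, $\oh(1,0)$, and $\oh(0,1)$. In case (b),
they hold because conics and lines cut out complete linear series on a
plane cubic.

Suppose (iii) fails. Since $\varphi^{-1}(p)$ has length 2, the
restriction of $\LL$ to $\Gamma\times\varphi^{-1}(p)$ is then the
pull-back of a line bundle $L$ on $\Gamma$. By (ii), a basis of
$H^0(\Gamma,L)$ determines a frame of $W|_{\varphi^{-1}(p)}$. In this
frame, $\Gamma$ lies in the plane $\{w=\overline w\}\subset X_p$. The
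three forms which take the alternating part of a Hermitian matrix vanish
on this plane. By (i), they span the net. Then $\Gamma$ contains the
plane, a contradiction.
\end{proof}

\begin{lm}
\label{codim}
The nets at $p$ which are not good have codimension at least $1$ in
$\Hom(U_p,\VV_p)$. If $p$ is not a branch point, they have codimension
at least $2$.
\end{lm}
\begin{proof}
At a branch point, the general net is clearly of type (b). At any other
point, consider the pairs $(A,x)$ where $x\in X_p$ is a common zero of
the $A_i$ at which the differentials $dA_i$ are dependent. These pairs
form a fiber bundle over $X_p$ with irreducible fibers. Their image
$\Delta\subset\Hom(U_p,\VV_p)$ is therefore closed and irreducible. It
is a proper subset by Bertini's Theorem. Outside $\Delta$, the scheme
$\Gamma$ is a nonsingular curve, connected by the Koszul resolution.

It remains to find one good net in $\Delta$. The equations
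$x_1y_1=x_2y_2=x_3y_3$ define the blow-up of $\proj^2$ at the three
coordinate points. Its hyperplane sections correspond to the cubics
through these points. Choose an irreducible such cubic with a node away
from the three points.
\end{proof}

The tangent space at $A$ to the space of nets, modulo the tangent space
to the $G_p$-orbit, will be denoted by $C_A$. We postpone the proof of
the next statement to Section \ref{heis}.

\begin{lm}
\label{oneform}
Suppose $p$ is not a branch point and $\Gamma$ is a nonsingular curve.
Then $C_A$ is spanned by the variations of $A$ which fix $A_2$ and
$A_3$.
\end{lm}

\subsection{Nets over $\proj^1$}
A {\em net} is a map $A:U\to\VV$. The net is {\em good} if it is good
at every point of $\proj^1$. We order the summands of $U$ as in
(\ref{data}), so the form $A_1$ corresponds to a trivial summand.

\begin{lm}
\label{generic}
If $W$ is admissible, the general net defines a nonsingular curve over
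the generic point of $\proj^1$.
\end{lm}
\begin{proof}
We work over $\overline K$, where $X$ is the Segre variety
$\proj^2\times\proj^2\subset\proj^8$. Let
$\Lambda\subset\VV_{\overline K}$ be spanned by the summands of positive
degree. Then $\dim\Lambda\geq3j$. The complex vector space $\Hom(U,\VV)$
spans $\VV_{\overline K}^{3-j}\oplus\Lambda^j$, and so is Zariski dense
in it. It suffices to find $j$ forms in $\Lambda$ whose differentials
are independent at all but finitely many of their common zeros. The
remaining $3-j\geq1$ forms can then be chosen by Bertini's Theorem. For
$j=0$, there is nothing to prove.

The subspace $\Lambda$ is invariant under
$\operatorname{Gal}(\overline K/K)$. As $B$ is connected, some element
of this group exchanges the two factors of $X$.

Let $j=1$. A linear space of bilinear forms of rank at most 1 has a
common linear factor in one of the two sets of variables. A Galois
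invariant one has a common factor in both, and so has dimension at most
1. Hence $\Lambda$ contains a form of rank at least 2. Its divisor has
at most one singular point.

Let $j=2$. The base locus of $\Lambda$ is $X\cap\Pi$ for a linear space
$\Pi\subset\proj^8$ of dimension at most 2. The planes in $X$ are the
fibers of the two projections, and none is Galois invariant. Hence
$\dim X\cap\Pi\leq1$. At a base point $x$, the differentials of the
forms in $\Lambda$ have common kernel $T_xX\cap T_x\Pi$. They therefore
span a space of dimension at least 2. Two general forms in $\Lambda$
then have independent differentials at a general point of each component
of the base locus. Away from the base locus, Bertini's Theorem applies.
\end{proof}

\begin{pr}
\label{allgood}
For every $B$, the general net on a general bundle $W$ is good.
\end{pr}
\begin{proof}
Let $D$ be an irreducible variety with a smooth morphism to the stack of
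admissible bundles. By (\ref{sections}), the nets form a vector bundle
over $D$. Let $Y$ be the dense open set of nets satisfying the
conclusion of Lemma \ref{generic}.

Fix $(W,A)\in Y$. The infinitesimal action on $A$ defines an exact
sequence on $\proj^1$:
$$\End(U)\oplus\varphi_*\End(W)\stackrel{\alpha}{\longrightarrow}
U^\vee\otimes\VV\longrightarrow\mathcal C\longrightarrow0.$$
The fiber of $\mathcal C$ at $p$ is $C_{A(p)}$. The variations of $A_1$
form a summand $\VV\subset U^\vee\otimes\VV$ which is globally
generated. By Lemma \ref{oneform}, this summand surjects onto
$\mathcal C$ at a general point. Hence $\mathcal C$ has no line bundle
summand of negative degree. We conclude $\mathcal C$ is globally
generated.

Cover $\proj^1$ by two affine open sets. A section of $\mathcal C$ lifts
to sections $\delta_1,\delta_2$ of $U^\vee\otimes\VV$ on these sets,
with $\delta_1-\delta_2=\alpha(x)$ on the intersection. The cocycle $x$
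defines a first order deformation of $(U,W)$ on which the deformations
$\delta_i$ of $A$ glue. Since $U$ is rigid and $D$ is versal, this
deformation comes from a tangent vector to $Y$.

Now fix $p\in\proj^1$. Locally on $D$, trivialize the universal bundle
along $\varphi^{-1}(p)$. Evaluation at $p$ and the group action define a
morphism
$$G_p\times Y\to\Hom(U_p,\VV_p).$$
By the two preceding paragraphs, the tangent space of $Y$ surjects onto
$C_{A(p)}$. The morphism is therefore smooth. By Lemma \ref{codim}, the
points of $Y$ which are not good at $p$ have codimension at least 1,
and at least 2 for all but finitely many $p$. The union of these loci
over all $p$ is not dense in $Y$.
\end{proof}

\subsection{Proof of Lemma \ref{oneform}}
\label{heis}
Identify $U_p$ with its image in $\VV_p$. Let $L_1,L_2$ be the two
bundles of degree 3 on $\Gamma$, and let $N=U_p^\vee\otimes H$ be the
normal bundle of $\Gamma$ in $X_p$. By Lemma \ref{good}(i),
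$$H^0(N)=\Hom(U_p,\VV_p/U_p),\qquad C_A=H^0(N)/H^0(X_p,T_{X_p}).$$
The Euler sequences and Lemma \ref{good}(ii) identify the cokernel of
$$H^0(X_p,T_{X_p})\to H^0(\Gamma,T_{X_p}|_\Gamma)$$
with $H^1(\oh_\Gamma)^2$. The normal sequence then gives an exact
sequence
\begin{equation}
\label{three}
H^1(\oh_\Gamma)^2\to C_A\to H^1(T_\Gamma).
\end{equation}

The translations of $\Gamma$ by 3-torsion points preserve $L_1$ and
$L_2$. They therefore extend to an action of $(\Z/3)^2$ on $X_p$. The
sequence (\ref{three}) is equivariant, and translations act trivially on
the outer terms. As the group is finite, it acts trivially on $C_A$.

Lift two generators of $(\Z/3)^2$ to linear automorphisms of $H^0(L_1)$
and $H^0(L_2)$. On both spaces, the commutator of the lifts is the same
primitive cube root of unity $\zeta$, given by the Weil pairing ([M],
\S 23). On $\VV_p=H^0(L_1)\otimes H^0(L_2)$, the commutator is
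$\zeta^2$. By taking determinants, we see that every subspace of $\VV_p$
invariant under both lifts has dimension divisible by 3.

Via the trace pairing, a linear function on $C_A$ is a map
$$\xi:\VV_p/U_p\to U_p.$$
Since the action on $C_A$ is trivial, $\xi$ commutes with the lifts. Its
image is then either $0$ or $U_p$. If $\xi$ annihilates all the
variations fixing $A_2$ and $A_3$, its image lies in the span of $A_2$
and $A_3$. Hence $\xi=0$. \qed

\section{\bf Selmer spaces}
\label{selmer}
\subsection{The surface of a good net}
Let $A$ be a good net on an admissible bundle $W$. By (\ref{eval}), $A$
defines a section of $U^\vee\otimes H$ on $X$. Let $S\subset X$ be the
zero scheme, with projection
$$\pi:S\to\proj^1.$$
Since $S$ is cut out by three equations and all the fibers are curves,
$\pi$ is flat.

Although $X$ is not proper over the branch points, $\pi$ is proper.
Indeed, choose a relatively compact analytic neighborhood of a fiber.
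The nearby fibers meet the neighborhood, since $\pi$ is open, and miss
its boundary. As they are connected, they are contained in it.

By (\ref{data}), (\ref{canX}), and adjunction,
$$\omega_{S/\proj^1}\cong\pi^*\oh(2g+2-\deg W-\deg U)=\pi^*\oh(h).$$
The fibers of $\pi$ are integral with at most one node. Hence, $S$ has
at worst singularities $xy=t^k$, and its minimal resolution is the
minimal regular model of the generic fiber. The Jacobian $E$ of the
generic fiber is semistable of height $h$. Every fiber has nonsingular
points, so $(S,H)$ determines a class in $\Sel_6(E)$ by Hensel's Lemma.
By Lemma \ref{good}(i),
\begin{equation}
\label{push}
\pi_*H=\VV/U,\qquad \deg\pi_*H=2j+3\epsilon.
\end{equation}

Let $J=\Pic^3(S/\proj^1)$. As the fibers of $\pi$ are integral, $J$ is a
separated surface, smooth over $\proj^1$. Its relative tangent bundle is
the pull-back of $R^1\pi_*\oh_S=\oh(-h)$. The canonical bundle of $J$ is
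therefore the pull-back of $\oh(h-2)$. The bundle $\LL$ on
$S\times_{\proj^1}B$ defines a morphism over $\proj^1$,
$$\beta:B\to J.$$

\begin{lm}
\label{recover}
The morphism $\beta$ is a closed embedding with normal bundle of degree
$-2\epsilon$. The fibration $\pi$ and the curve $\beta(B)\subset J$
determine the cover $B$, the projective bundle $\proj(W)$, and the
subbundle $U\subset\VV$ up to twist.
\end{lm}
\begin{proof}
Since $B$ is proper, $\beta$ is a closed embedding by Lemma
\ref{good}(iii). By adjunction, the normal bundle has degree
$$2g-2-2(h-2)=-2\epsilon.$$
The morphism $\beta$ determines $\LL$ up to a line bundle from $B$. By
Lemma \ref{good}(ii), $W^\vee$ is the direct image of $\LL$ on $B$. The
evaluation map $W^\vee\to\LL$ determines (\ref{eval}) on $S$. Finally,
$U$ is the kernel of $\VV\to\pi_*H$.
\end{proof}

\subsection{Dominance}
Let $\ZZ$ be the stack of triples consisting of a double cover $B$ of
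genus $g$, the projective bundle of an admissible $W$, and a subbundle
of $\VV(W)$ isomorphic to $U$. By (\ref{twist}), the choice of $W$ does
not matter. By (\ref{sections}), $\ZZ$ is irreducible of dimension
\begin{equation}
\label{dim}
(2g+2)+8(g-1)+(27+9\epsilon-9)=10h+2-\epsilon.
\end{equation}
Goodness is a constructible condition. By Proposition \ref{allgood}, we
may replace $\ZZ$ by a dense open substack of finite type consisting of
good nets.

We next construct a rational variety dominating $\ZZ$. Choose a large
integer $k$ with $2k\equiv\deg W$ modulo 3. There is a line bundle $L$
of degree $m=(2k-\deg W)/3$ satisfying
$\det(W\otimes L)\cong\varphi^*\oh(k)$. For general $W$, the bundle
$W\otimes L$ is globally generated. Two general sections are then
everywhere independent, and give an extension
\begin{equation}
\label{ext}
0\to\oh_B^2\to W\otimes L\to\varphi^*\oh(k)\to0.
\end{equation}
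Replacing $(W,U)$ by $(W\otimes L,U(-m))$ does not change $X$, $S$, or
the restriction of $H$ to the generic fiber. Let $Z$ parametrize the
following successive choices:
\begin{enumerate}
\item[(i)] A binary form $f$ of degree $2g+2$ with distinct roots,
defining the cover $B:\ y^2=f$.
\item[(ii)] A general class in $H^1(B,\varphi^*\oh(-k))^2$, defining an
extension (\ref{ext}).
\item[(iii)] A general map $U(-m)\to\VV(W\otimes L)$.
\item[(iv)] An isomorphism $\pi_*\omega_{S/\proj^1}\cong\oh(h)$.
\end{enumerate}
Each step is an open subset of a vector bundle over the preceding one.
Hence $Z$ is rational. By construction, $Z$ dominates $\ZZ$.

The choice (iv) determines Weierstrass coefficients for the Jacobian. We
obtain a morphism
$$\Phi:Z\to H^0(\oh(4h))\oplus H^0(\oh(6h)).$$

\begin{pr}
\label{dominant}
The morphism $\Phi$ is dominant.
\end{pr}
\begin{proof}
Scaling the isomorphism (iv) scales $(a,b)$ with weights $(4,6)$. It is
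therefore enough to show that the induced morphism from $\ZZ$ to the
weighted projective space of dimension $10h+1$ is dominant. By
(\ref{dim}), we need only prove that its fibers have dimension at most
$1-\epsilon$.

Fix the curve $E$. The group $\Sel_6(E)$ is finite, so there are
finitely many possibilities for the generic fiber of $\pi$. The surface
$S$ is obtained from the minimal regular model by contracting all the
components but one in each fiber. Hence, there are finitely many
possibilities for $S$. For each of them, the point of $\ZZ$ is
determined by the point $[\beta(B)]$ of the Hilbert scheme of $J$, by
Lemma \ref{recover}. The tangent space to the Hilbert scheme there is
the space of sections of a line bundle of degree $-2\epsilon$ on $B$.
Its dimension is at most $1-\epsilon$.
\end{proof}

\subsection{Components}
Let $\mathcal E\to\proj^1\times\WW_h$ be the smooth locus of the
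Weierstrass family. We require two facts about the Selmer space (see
[L], \S\S 3-4, and [FLR], \S 2).
\begin{enumerate}
\item[(S1)] $\Sel_{n,h}$ represents the first higher direct image of
$\mathcal E[n]$ on $\WW_h$. It is finite and \'etale over $\WW_h$, with
geometric fibers
$$H^1(\proj^1,\mathcal E[n])=\Sel_n(E)\cong(\Z/n)^{12h-4}.$$
\item[(S2)] For $h\geq2$, the space $\Sel_{n,h}$ has exactly
$\sum_{m|n}m$ geometric irreducible components.
\end{enumerate}
Over $\com$, statement (S2) rests on the monodromy calculation of [dJF].
The Weierstrass equations in [L] include an $x^2$ term. Removing it and
restricting to the open set $\WW_h$ do not affect the components.

The order of a class is constant on each component. The classes of
$\Sel_{6,h}$ killed by 2 and by 3 form the spaces $\Sel_{2,h}$ and
$\Sel_{3,h}$. By (S2), the number of components consisting of classes of
order 6 is
$$12-3-4+1=6.$$

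Replace $Z$ by the open set $\Phi^{-1}(\WW_h)$, which is nonempty by
Proposition \ref{dominant}. At a node with local equation $xy=t^k$, the
discriminant vanishes to order $k$. The surfaces $S$ are therefore now
nonsingular. The sixth roots of $H$ in $\Pic^1(S/\proj^1)$ form a torsor
under $\mathcal E[6]$ on $\proj^1\times Z$. By (S1), the torsor defines
a lift of $\Phi$,
$$\sigma:Z\to\Sel_{6,h},$$
which sends a point to the class of $(S,H)$. Since $\Phi$ is dominant,
the image of $\sigma$ is dense in an irreducible component
$\Sigma_{\epsilon,j}$.

\begin{lm}
\label{order}
The classes in $\Sigma_{\epsilon,j}$ have order $6$.
\end{lm}
\begin{proof}
If the class of $(S,H)$ is killed by 2, then $H$ is a cube on the
generic fiber. If the class is killed by 3, then $H$ is a square there.
In either case, extend the root to a line bundle $F$ on $S$. The fibers
are integral, so $H$ differs from $F^3$ or $F^2$ by a pull-back from
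$\proj^1$.

Consider the first case. We have $\chi(\oh_S)=h$ and
$\omega_S=\pi^*\oh(h-2)$. For a line bundle $P$ of degree $n>0$ on the
fibers, Riemann-Roch gives
$$\deg\pi_*P=\tfrac12\,(P\cdot P)-\left(\tfrac n2-1\right)h.$$
Apply the formula to $F$ and $F^3$. The rank 4 subsheaf
$\operatorname{Sym}^3\pi_*F\subset\pi_*F^3$ is found to have slope
$\mu(\pi_*F^3)+h/3$. Hence $\pi_*H$ has a quotient bundle of rank 2 and
slope at most
$$\frac{2j+3\epsilon}{6}-\frac{2h}{3}\leq\frac76-\frac43<0.$$
However, $\pi_*H$ is globally generated by (\ref{push}).

In the second case, $F$ identifies $J$ with $\Pic^0(S/\proj^1)$. The
latter is an open set of the Weierstrass surface of $E$, which is
nonsingular with irreducible fibers. Let $O$ be the zero section, and
let $\mathfrak f$ be the class of a fiber. The curve $\beta(B)$ meets a
general fiber in two points with sum zero, as $\Nm(\LL)=H$. Hence
$$\beta(B)\sim2O+c\,\mathfrak f$$
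for an integer $c$. Since $O^2=-h$ and $\beta(B)\cdot O\geq0$, we find
$c\geq2h$. Then $\beta(B)^2=4c-4h>0$, contrary to Lemma \ref{recover}.
\end{proof}

\begin{lm}
\label{distinct}
The six components $\Sigma_{\epsilon,j}$ are distinct.
\end{lm}
\begin{proof}
If two of the morphisms $\sigma$ dominate the same component, their
images share a point. The two surfaces over this point are both the
minimal regular model of the same curve, so they coincide. The two
bundles $H$ agree on the generic fiber, and so differ by a pull-back
from $\proj^1$. The degrees of the rank 6 bundles $\pi_*H$ then agree
modulo 6. By (\ref{push}), these degrees are $2j+3\epsilon$ modulo 6,
and the residue determines $(\epsilon,j)$.
\end{proof}

By Lemmas \ref{order} and \ref{distinct}, every component consisting of
classes of order 6 is dominated by one of the rational varieties $Z$.
Every element of $(\Z/6)^{12h-4}$ is a multiple of an element of order
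6. Each remaining component is therefore the image of some
$\Sigma_{\epsilon,j}$ under multiplication by 2, 3, or 6.

Finally, the tower of vector bundles defining $Z$, the Weil restriction,
and the torsor of sixth roots are all constructed over $\Q$. After
shrinking $Z$, the morphism $\sigma$ is thus a $\Q$-morphism from an
open subset of an affine space over $\Q$. The main result follows.

\begin{tm}
\label{main}
For every $h\geq2$, each of the $12$ geometric irreducible components of
$\Sel_{6,h}$ is defined over $\Q$ and is unirational over $\Q$. The six
components consisting of classes of order $6$ are the
$\Sigma_{\epsilon,j}$. The general class in $\Sigma_{\epsilon,j}$ is cut
out by a net of Hermitian forms with numerical data (\ref{data}).
\end{tm}

\end{document}
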